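# Information Percolation and logarithmic depth for Random Quantum Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that circuits of independent Haar-random two-qubit gates on $n$ qubits form approximate unitary $k$-designs, with relative error, in the optimal depth $O(\log n)$ for every fixed $k$. More precisely, depth $(k\log n+\log(1/\varepsilon))\,\mathrm{polylog}\,k$ suffices whenever a bounded number of consecutive layers always connects the qubits. This covers the brickwork circuit in every dimension, with no gates removed. For gates placed independently at random we obtain a corresponding bound in terms of the minimum cut, so that $O(n\log n)$ gates suffice on the complete graph. On lattices the product $k\log n$ improves to the sum $k+\log n$.

Higher moments of random circuits are sums over domain-wall histories with signed weights. Our decomposition of them resembles the refinement of information percolation that Sly and Yang introduced for the Potts model. The part of a domain wall that averages to equilibrium is split off, and only the residual is charged in an overlap estimate. This yields a logarithmic Sobolev inequality whose constants depend neither on $n$ nor on the geometry.

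## 1. Introduction

### 1.1. Unitary designs from shallow random circuits

A unitary $k$-design is a random unitary whose first $k$ moments agree with those of Haar measure. How long a circuit of local random gates takes to become one is the basic mixing question for random quantum circuits. Spectral gap estimates give a depth linear in the number $n$ of qubits [5, 6]. Schuster, Haferkamp and Huang [20], and independently LaRacuente and Leditzky [14], discovered that depth $O(\log n)$ is possible even on a line. Their proofs use circuits built from small patches, which are kept apart until each patch has mixed.

The standard models, such as brickwork and all-to-all circuits, have no such patches. Deleting gates can speed up convergence [2], so the bounds for patched circuits do not transfer to them. For $k=2$ the moments are partition functions with positive weights, and logarithmic depth is known for related statistics in some geometries [7, 11]. For $k\ge3$ the weights have both signs [12].

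This paper proves logarithmic depth for the standard models, for all moments and with relative error. The only geometric assumption is connectivity.

### 1.2. Main results

Let $V$ be a set of $n$ qubits. A *gate* is a pair $e\subset V$ carrying an independent Haar-random element of $U(4)$. A *layer* is a set of disjoint gates. A group of layers is *connected* if its gates form a connected graph on $V$. The unitary $U$ computed by the circuit is an *$\varepsilon$-approximate $k$-design* if the map $\Phi(f)=\mathbb E[U^{\otimes k}fU^{*\otimes k}]$ satisfies
$$(1-\varepsilon)\Phi_{\rm Haar}\preceq\Phi\preceq(1+\varepsilon)\Phi_{\rm Haar},$$
where $\preceq$ is the completely positive order.

Throughout, $k\ge2$, $\varepsilon\in(0,1)$ and $n\ge r:=\lceil C_0\log k\rceil$, where $C_0$ is a large absolute constant. We write $\gamma=\gamma(k)$ for the known lower bound on the spectral gap of the one-dimensional chain. It satisfies $\gamma^{-1}\le\mathrm{polylog}\,k$; see Theorem 2.1. Set
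$$T_\star:=\gamma^{-1}\bigl(k\log k\,\log(nk)+\log(1/\varepsilon)\bigr).$$

**Theorem 1.1 (Layered circuits).** *For every $h$ there is $C_h<\infty$ with the following property. If a circuit contains at least $C_hT_\star$ disjoint connected groups, each of at most $h$ consecutive layers, then it is an $\varepsilon$-approximate $k$-design.*

The graph may change from one group to the next. The second theorem treats gates whose positions are random.

**Theorem 1.2 (Randomly placed gates).** *There is an absolute constant $C$ with the following property. Let $\nu$ be a probability measure on pairs of qubits that gives mass at least $\varphi>0$ to the pairs crossing each nontrivial cut of $V$. Then a circuit of $t\ge C\varphi^{-1}T_\star$ gates, with positions drawn independently from $\nu$, is an $\varepsilon$-approximate $k$-design.*

For the complete graph one can take $\varphi=2/n$, and for a uniform edge of a connected graph $(V,E)$ one can take $\varphi=1/|E|$. Thus, for fixed $k$ and $\varepsilon$, order $n\log n$ gates suffice on the complete graph and on every connected graph of bounded degree. This order, and the order $\log n$ in Theorem 1.1, are optimal by Proposition 5.1.

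On lattices the contributions of $k$ and $n$ separate.

**Theorem 1.3 (Additive depth).** *Let $G$ be a connected graph on $V$ whose balls of radius $\rho$ have at most $(2\rho+1)^d$ vertices, for all $\rho\ge1$. Suppose the circuit is a succession of groups of $h$ layers, each using every edge of $G$ and no other pair. Then it is an $\varepsilon$-approximate $k$-design once its depth is at least*
$$C_{h,d}\,\gamma^{-1}\bigl(\log(n/\varepsilon)+k\log^2k\bigr).$$

This applies to brickwork circuits on boxes and tori in any fixed dimension. We expect that the growth assumption is unnecessary, but we do not prove this.

**Conjecture 1.4.** *In Theorems 1.1 and 1.2, $T_\star$ can be replaced by $(k+\log(n/\varepsilon))\,\mathrm{polylog}\,k$.*

### 1.3. Background and related work

Brandão, Harrow and Horodecki [5] proved that one-dimensional circuits are designs in depth $n\,\mathrm{poly}(k)$. Chen, Haah, Haferkamp, Liu, Metger and Tan [6] improved this to $(nk+\log(1/\varepsilon))\,\mathrm{polylog}\,k$. Gap estimates for general graphs and architectures appear in [3, 17]. The usual passage from a gap to a design loses a factor of order $nk$.

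Harrow and Mehraban [10] obtained depth $n^{1/d}\,\mathrm{poly}(k)$ for a particular $d$-dimensional architecture. They conjectured that order $n\log n$ gates suffice on the complete graph when $k=2$. Dalzell, Hunter-Jones and Brandão [7] proved anticoncentration, a consequence of the $2$-design property, with $O(n\log n)$ gates in one dimension and on the complete graph. They conjectured the same for all regularly connected architectures. Theorem 1.2 proves the first conjecture for every $k$. Theorems 1.1 and 1.2 prove the second, in the stronger form of $k$-designs, for architectures connected within boundedly many layers and for independently placed gates. The definition in [7] also admits other layouts, which we do not treat.

The closest earlier results known to us are the following.

- The patched circuits of [20] have depth $k\,\mathrm{polylog}(k)\log(n/\varepsilon)$.
- Heinrich, Haferkamp, Roth and Helsen [11] derive relative-error *state* $2$-designs from anticoncentration.
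- LaRacuente [13] uses entropy decay to obtain *additive-error* designs from unstructured circuits of polylogarithmic depth.
- Zhang, Vijay, Gu and Bao [23] construct one-dimensional designs of depth $O(\log(n/\varepsilon))+2^{O(k\log k)}$ from Clifford circuits with additional gates.

Information percolation is due to Lubetzky and Sly [15], and uses an overlap bound of Miller and Peres [16]. The refinement that our decomposition resembles is due to Sly and Yang [22]. We use their terminology but none of their theorems. The route from a logarithmic Sobolev inequality to uniform mixing is classical [8, 9], and its matrix version goes back to [19].

### 1.4. Proof idea

In information percolation, the histories that can carry information from the initial state are called Red. Sly and Yang observed that counting all of them is wasteful when influences have signs. After averaging, a Red history splits into a *Yellow* part, which agrees with equilibrium, and a *Strong Red* residual. Only the residual enters the overlap bound. Its weight is computed by cutting histories at regeneration points into *sausages*.

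For random circuits, equilibrium means that all qubits carry the same permutation of the $k$ tensor copies. We order the qubits along a spanning tree, group them into blocks, and follow the permutation from block to block. A change of permutation is Red. Different permutations are not orthogonal, so a short Red excursion has a nonzero mean. Summed over positions, these means would produce an error exponential in $n$.

We therefore split each change into a Yellow multiple of the current permutation and an orthogonal Strong Red residual. This gives an orthonormal basis of histories with two properties. First, the number of Strong Red blocks is controlled by the Dirichlet form of the circuit. Second, in a product of four histories, a Strong Red block belonging to only one of them has weight zero at a regeneration point. Every sausage must then begin with an overlap, which gives an $L^2\to L^4$ estimate that is uniform in $n$.

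Together these yield a logarithmic Sobolev inequality. An exponential form of the detectability lemma lets us apply it to parallel layers. For Theorem 1.3 we use the Yellow splitting a second time, now in the backward light cones of the circuit.

### 1.5. Organization of the paper

Section 2 introduces the moment operators and reduces the design property to an $L^2\to L^\infty$ estimate. Section 3 constructs the histories. Section 4 gives the sausage decomposition and deduces hypercontractivity. Section 5 proves Theorems 1.1 and 1.2 and the matching lower bound. Section 6 proves Theorem 1.3. Appendix A contains the deferred detectability estimate.

## 2. Model, Moment Operators, and Spectral Gap

### 2.1. Moment operators

For a set $A$ of qubits, let $\mathcal A_A$ be the algebra of operators on $k$ copies of $(\mathbb C^2)^{\otimes A}$. With $\tau$ the normalized trace, put
$$\langle f,g\rangle=\tau(f^*g),\qquad \|f\|_p=\tau(|f|^p)^{1/p}.$$
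An unmarked norm is the $L^2$ norm or the $L^2\to L^2$ operator norm. We use the Hölder inequality and the Riesz–Thorin and Stein interpolation theorems for these Schatten norms.

Let $P_Af=\int U^{\otimes k}fU^{*\otimes k}\,dU$, with $U$ Haar distributed on the qubits of $A$, and let $Q_A=1-P_A$. The map $P_A$ is an orthogonal projection on $L^2$ and a contraction on every $L^p$. Projections for disjoint sets commute, and $P_AP_{A'}=P_{A'}$ when $A\subset A'$.

For $\pi\in S_k$, let $u_\pi^A=\bigotimes_{x\in A}u_\pi^x$ be the unitary permuting the $k$ copies of $A$. By Schur–Weyl duality, the range of $P_A$ in $\mathcal A_A$ is spanned by the $u^A_\pi$. We have $\tau(u_\pi^A)=2^{-|A||\pi|}$, where $|\pi|$ is $k$ minus the number of cycles of $\pi$.

Choose $C_0$ so large that $k^22^{-r}\le\delta:=1/20$. For $|A|\ge r$,
$$\sum_{\pi\ne\mathrm{id}}\tau(u_\pi^A)=\prod_{j<k}\bigl(1+j2^{-|A|}\bigr)-1\le k^22^{-|A|}\le\delta. \tag{2.1}$$
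Hence the Gram matrix of $(u_\pi^A)_{\pi\in S_k}$ is within $k^22^{-|A|}$ of the identity in operator norm.

### 2.2. Spectral gap and spanning trees

We use one earlier result on random circuits.

**Theorem 2.1 ([5, 6]).** *If $C_0$ is large enough, there are an absolute constant $C_1$ and numbers $\gamma=\gamma(k)\in[r^{-C_1},1]$ such that, for all $m\ge r$,*
$$\sum_{i=1}^{m-1}Q_{\{i,i+1\}}\ \ge\ \gamma\,Q_{\{1,\dots,m\}}.$$

Here [5] reduces the gap of a chain of any length to that of a chain of $O(\log k)$ qubits, losing a factor $O(\log k)$. The estimates of [6] bound the latter gap below by an inverse polynomial in the number of qubits.

The ordering in the next lemma is a form of Sekanina's theorem on the cube of a tree [21].

**Lemma 2.2.** *The vertices of any tree $\mathcal T$ can be ordered $x_1,\dots,x_m$ so that consecutive vertices are at distance at most $3$ and*
$$\sum_{i<m}Q_{\{x_i,x_{i+1}\}}\le24\sum_{e\in\mathcal T}Q_e.$$

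*Proof.* Follow the depth-first walk around $\mathcal T$. List each vertex of even depth at its first visit, and each vertex of odd depth at its last visit. The root is listed at time $0$. If step $2j$ goes down, it lists the vertex occupied at time $2j$. If it goes up, it lists the vertex occupied at time $2j-1$. Thus the listing times cut the walk into segments of at most three steps. Each edge is used at most twice.

Let $y_0,\dots,y_\ell$, with $\ell\le3$, be the tree path between two consecutive listed vertices. Let $S_e$ be conjugation by the swap gate on $e$. Since $S_eP_e=P_e$, we have $\|(S_e-1)f\|\le2\|Q_ef\|$. The operator $Q_{\{y_0,y_\ell\}}$ is conjugate to $Q_{\{y_{\ell-1},y_\ell\}}$ by the product of the swaps on the other edges of the path. Therefore
$$\|Q_{\{y_0,y_\ell\}}f\|^2\le\Bigl(2\sum_{j=1}^\ell\|Q_{\{y_{j-1},y_j\}}f\|\Bigr)^2\le12\sum_{j=1}^\ell\|Q_{\{y_{j-1},y_j\}}f\|^2.$$
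Summing over the segments proves the claim. ∎

Call $H=\sum_ec_eQ_e$ *spanning* if the vector $(c_e)$ dominates a convex combination of indicators of spanning trees of $V$. By Theorem 2.1 and Lemma 2.2, every spanning $H$ satisfies
$$H\ge(\gamma/24)\,Q_V. \tag{2.2}$$

### 2.3. Rounds

The moment operator $K$ of a circuit is the ordered product of the $P_e$ over its gates, averaged over the positions if these are random. It contracts every $L^p$ and satisfies $KP_V=P_VK=P_V$. Its adjoint $K^*$ is the moment operator of the reversed circuit.

We call $K$ a *round* with parameter $s\in(0,1]$ if, for some spanning $H$,
$$\|\mathrm e^{sH}K\|\le1\qquad\text{and}\qquad\|\mathrm e^{sH}K^*\|\le1.$$
By (2.2), a round satisfies
$$\|K-P_V\|=\|Q_VK\|\le\|Q_V\mathrm e^{-sH}\|\le\mathrm e^{-s\gamma/24}. \tag{2.3}$$

**Proposition 2.3 (Exponential detectability).** *For every $h$ there is $s(h)\in(0,1]$ such that the following holds. If $K$ is the moment operator of at most $h$ layers, and $H=\sum_eQ_e$ is summed over their gates, then $\|\mathrm e^{s(h)H}K\|\le1$. In particular, a connected group of at most $h$ layers is a round with parameter $s(h)$.*

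The proof is in Appendix A.

**Lemma 2.4.** *In the setting of Theorem 1.2, a single gate is a round with parameter $\varphi/2$.*

*Proof.* Let $c_e=2\nu(e)/\varphi$, so that every cut has weight at least $2$. The theorem of Nash-Williams and Tutte [18] says that a $2m$-edge-connected multigraph has $m$ edge-disjoint spanning trees. Apply it with $\lceil mc_e\rceil$ copies of each $e$, and let $m\to\infty$. By compactness, $H=\sum_e c_eQ_e$ is spanning. With $s=\varphi/2$ we have $K=1-sH\ge0$. The claim follows because $\mathrm e^x(1-x)\le1$ on $[0,1]$. ∎

### 2.4. Relative error and the doubled system

Let $V'$ be a second copy of $V$, let $W=V\sqcup V'$, and let $\mathbf P=P_V\otimes P_{V'}$. A *doubled round* is a tensor product $\mathbf K$ of two rounds with the same parameter $s$, acting on $\mathcal A_W$. Its adjoint is also a doubled round. If $\mathbf H=H+H'$ is the sum of the two spanning operators, then
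$$\|\mathrm e^{s\mathbf H}\mathbf K\|\le1,\qquad\|\mathbf K-\mathbf P\|\le\mathrm e^{-s\gamma/24}. \tag{2.4}$$

Consider a circuit made of independent rounds $K_1,\dots,K_{2J}$, applied in this order. Put $\mathbf K_i=K_{J+i}\otimes K_{J+1-i}^*$ for $1\le i\le J$.

**Lemma 2.5.** *Let $J=2j+u$ with $u\ge1$. Suppose that $\mathbf K_J\cdots\mathbf K_{J-j+1}$ and $(\mathbf K_j\cdots\mathbf K_1)^*$ both have $L^2\to L^\infty$ norm at most $\Lambda$. Then the circuit is an $\varepsilon$-approximate $k$-design whenever $\Lambda^2\mathrm e^{-s\gamma u/24}\le\varepsilon$.*

*Proof.* By duality the first $j$ factors have $L^1\to L^2$ norm at most $\Lambda$. Applying (2.4) to the middle $u$ factors gives
$$\|\mathbf K_J\cdots\mathbf K_1-\mathbf P\|_{1\to\infty}\le\varepsilon.$$

Put $D=2^{nk}$. Let $\Omega\in\mathcal A_W$ be the projection onto the maximally entangled unit vector $|\Omega\rangle\in\mathbb C^D\otimes\mathbb C^D$, so that $\|\Omega\|_1=D^{-2}$. If $U=U_2U_1$ is the division of the circuit into its two halves, then
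$$(U^{\otimes k}\otimes1)|\Omega\rangle=\bigl(U_2^{\otimes k}\otimes(U_1^{\mathsf T})^{\otimes k}\bigr)|\Omega\rangle.$$
Transposition reverses the order of the gates and preserves Haar measure. Hence the Choi matrices of $\Phi$ and $\Phi_{\rm Haar}$ are $\mathbf K_J\cdots\mathbf K_1\Omega$ and $\mathbf P\Omega$. They differ by at most $\varepsilon D^{-2}$ in operator norm.

We finish as in [5]. The support of $\mathbf P\Omega$ is the span of all vectors $(U^{\otimes k}\otimes1)|\Omega\rangle$, so it contains the support of the other Choi matrix. By Schur orthogonality, an irreducible constituent of $U\mapsto U^{\otimes k}$ with dimension $d_1$ and multiplicity $d_2$ contributes to $\mathbf P\Omega$ the eigenvalue $d_2/(Dd_1)\ge D^{-2}$. These are all its nonzero eigenvalues. The difference of the Choi matrices therefore lies between $-\varepsilon\mathbf P\Omega$ and $\varepsilon\mathbf P\Omega$, which is the design property. ∎

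Additional gates before, between or after the rounds insert operators that contract every $L^p$ and fix $\mathbf P$ on both sides. They do not affect this lemma or the estimates of Sections 4 and 5.1, and we omit them from the notation.

## 3. Information Percolation

Throughout this section, fix an ordering of $W$ and cut it into intervals $B_1,\dots,B_m$ with $r\le|B_i|<2r$. We call these intervals *blocks*.

### 3.1. Red refinement: Yellow and Strong Red

On a block $B$, and for $\sigma\ne\mathrm{id}$, write
$$u_\sigma=\tau(u_\sigma)\,1+u_\sigma^\circ.$$
The first term is the Yellow part of the Red transition $\sigma$, and $u_\sigma^\circ$ is its Strong Red part.

Define maps from $\ell^2(S_k\setminus\{\mathrm{id}\})$ to $\mathcal A_B$ by
$$\mathsf Uc=\sum_\sigma c_\sigma u_\sigma,\qquad\mathsf U^\circ c=\sum_\sigma c_\sigma u_\sigma^\circ.$$
By (2.1), the singular values of $\mathsf U$ lie in $[1-\delta,1+\delta]$, and $\|\mathsf U-\mathsf U^\circ\|\le\delta$. So the singular values of $\mathsf U^\circ$ lie in $[1-2\delta,1+2\delta]$. The isometry $\widetilde{\mathsf U}$ in the polar decomposition of $\mathsf U^\circ$ therefore satisfies
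$$\|\mathsf U-\widetilde{\mathsf U}\|\le3\delta. \tag{3.1}$$

The columns $w_\sigma$ of $\widetilde{\mathsf U}$ are orthonormal and traceless. Put $w_{\rm id}=1$, and complete these vectors to an orthonormal basis $(w_a)_{a\in I_B}$ of $\mathcal A_B$, with $S_k\subset I_B$. Then
$$\tau(w_a)=0\qquad\text{for all }a\ne\mathrm{id}. \tag{3.2}$$
Set $\bar a=a$ for $a\in S_k$, and $\bar a=\mathrm{id}$ otherwise.

A *history* is a sequence $\mathbf a=(a_1,\dots,a_m)$ with $a_i\in I_{B_i}$. Its *labels* are $\pi_0=\mathrm{id}$ and $\pi_i=\pi_{i-1}\bar a_i$. Its vector and its *Strong Red set* are
$$b_{\mathbf a}=\bigotimes_{i=1}^m u_{\pi_{i-1}}w_{a_i},\qquad S(\mathbf a)=\{i:a_i\ne\mathrm{id}\}.$$
At the first index where two histories differ, their incoming labels agree, so the corresponding factors are orthogonal. Counting dimensions shows that the $b_{\mathbf a}$ form an orthonormal basis of $\mathcal A_W$.

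Let $N_i$ be the orthogonal projection onto the span of the $b_{\mathbf a}$ with $i\in S(\mathbf a)$, and let $N=\sum_iN_i$.

### 3.2. Reduction to the Dirichlet form

**Proposition 3.1.** *As operators on $L^2$,*
$$N\le2+9\sum_{i<m}Q_{B_i\cup B_{i+1}}.$$

*Proof.* Fix $i$, and write $P=P_{B_i\cup B_{i+1}}$ and $Q=1-P$. We first show that
$$\|N_{i+1}Pf\|\le\tfrac12\|N_iPf\|. \tag{3.3}$$

The operators $N_i$, $N_{i+1}$ and $P$ act as the identity on the blocks after $B_{i+1}$. They also preserve each of the mutually orthogonal subspaces obtained by fixing $a_1,\dots,a_{i-1}$. So it suffices to work in $\mathcal A_{B_i}\otimes\mathcal A_{B_{i+1}}$ with a fixed incoming label $\pi$. Left multiplication by $u_\pi\otimes u_\pi$ is unitary and commutes with $P$, so we may take $\pi=\mathrm{id}$.

A vector in the range of $P$ has the form
$$F=c_0\,1\otimes1+\sum_{\sigma\ne\mathrm{id}}c_\sigma\,u_\sigma\otimes u_\sigma.$$
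Let $c=(c_\sigma)_{\sigma\ne\mathrm{id}}$. We have $N_iF=\sum_\sigma c_\sigma u_\sigma^\circ\otimes u_\sigma$. This is the image under $\mathsf U^\circ\otimes\mathsf U$ of a vector of norm $\|c\|$, so
$$\|N_iF\|\ge(1-2\delta)(1-\delta)\|c\|.$$
On the other hand, $N_{i+1}$ annihilates $1\otimes1$ and every $w_\sigma\otimes u_\sigma$. Hence, by (3.1),
$$\|N_{i+1}F\|\le\Bigl\|\sum_{\sigma\ne\mathrm{id}}c_\sigma(u_\sigma-w_\sigma)\otimes u_\sigma\Bigr\|\le3\delta(1+\delta)\|c\|.$$
Since $\delta=1/20$, this proves (3.3).

Writing $f=Pf+Qf$, we obtain $\|N_{i+1}f\|\le\frac12\|N_if\|+\frac32\|Qf\|$, and so
$$\|N_{i+1}f\|^2\le\tfrac12\|N_if\|^2+\tfrac92\|Q_{B_i\cup B_{i+1}}f\|^2.$$
Sum over $i$ and use $\|N_1f\|\le\|f\|$. ∎

## 4. Sausage decomposition and hypercontractivity

In this section we bound the overlap of four histories. We then convert that bound into a logarithmic Sobolev inequality and a smoothing estimate for rounds.

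### 4.1. Strong Red overlap

Put $M=2^{4rk}$ and $\theta=\log(60M^2)$, so that $\theta=O(k\log k)$. On every block, $|I_B|\le M$ and $\|w_a\|_\infty\le M$. The next estimate is an analogue for histories of Bonami's inequality [4].

**Proposition 4.1 (Overlap bound).** *For all $f\in\mathcal A_W$, we have $\|\mathrm e^{-\theta N}f\|_4^4\le2\|f\|_2^4$.*

*Proof.* Write $f=\sum_{\mathbf a} c_{\mathbf a}b_{\mathbf a}$ and
$$\lambda(S)=\Bigl(\sum_{S(\mathbf a)=S}|c_{\mathbf a}|^2\Bigr)^{1/2}.$$
We expand $\tau(gg^*gg^*)$ for $g=\mathrm e^{-\theta N}f$.

**Step 1: the weight of four histories.** Fix histories $\mathbf a^1,\dots,\mathbf a^4$, with labels $\pi^j_i$ and Strong Red sets $S_j$. Call an index *empty*, *single* or *multiple* according as it lies in none, exactly one, or at least two of the $S_j$. Put
$$\omega_i=\pi_i^1(\pi_i^2)^{-1}\pi_i^3(\pi_i^4)^{-1}.$$
The indices with $\omega_i=\mathrm{id}$ are the regeneration points, and $0$ is one of them.

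The signed weight $\tau(b_{\mathbf a^1}b_{\mathbf a^2}^*b_{\mathbf a^3}b_{\mathbf a^4}^*)$ is a product over the blocks. Its factors have three properties.

- If $i$ is empty, then $\omega_i=\omega_{i-1}$ and the factor is $\tau(u_{\omega_{i-1}})$. This equals $1$ if $\omega_{i-1}=\mathrm{id}$, and is at most $1/2$ otherwise.
- If $i$ is single and $\omega_{i-1}=\mathrm{id}$, then by cyclicity of the trace the factor is $\tau(w_a)$ or its conjugate, for some $a\ne\mathrm{id}$. It vanishes by (3.2).
- If $i$ lies in exactly $q$ of the sets $S_j$, the factor has modulus at most $M^q$.

Suppose the weight is nonzero, and let $S=\bigcup_jS_j$. If $S$ is nonempty, its least element must be multiple. For a single index $i$, let $\ell_i\ge0$ be the number of empty indices between $i$ and the preceding element of $S$. On all of these, $\omega\ne\mathrm{id}$. The weight therefore has modulus at most
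$$M^{\sum_j|S_j|}\prod_{i\text{ single}}2^{-\ell_i}.$$

At most $M^{|S_j|}$ histories have Strong Red set $S_j$, and each has $|c_{\mathbf a}|\le\lambda(S_j)$. Since $\sum_j|S_j|\ge|S|$, we obtain
$$\|g\|_4^4\le\sum_{S_1,\dots,S_4}60^{-|S|}\prod_{i\text{ single}}2^{-\ell_i}\prod_{j=1}^4\lambda(S_j), \tag{4.1}$$
where the sum is over quadruples for which $S$ is empty or begins with a multiple index.

**Step 2: summing over the positions of sausages.** A *sausage* consists of a multiple index together with the single indices that follow it before the next multiple index. The *shape* of $(S_1,\dots,S_4)$ records, for the elements $i\in S$ in increasing order, the set $\{j:i\in S_j\}$, and also $\ell_i$ when $i$ is single.

Fix a shape with $q$ sausages. The quadruple is then determined by the first indices $z_1<\dots<z_q$ of its sausages. Let $\mathcal I_j\subset\{1,\dots,q\}$ list the sausages that meet $S_j$. The set $S_j$ is a function of $z_{\mathcal I_j}=(z_l)_{l\in\mathcal I_j}$. This function is injective, because the shape specifies the sausage and the offset of each successive element of $S_j$.

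Put $F_j(z_{\mathcal I_j})=\lambda(S_j)$ if $z_{\mathcal I_j}$ arises from a quadruple of this shape, and $F_j=0$ otherwise. Injectivity gives $\|F_j\|_{\ell^2}\le\|f\|_2$.

Each variable $z_l$ occurs in at least two of the $F_j$, since each sausage starts at a multiple index. Hence
$$\sum_z\prod_{j=1}^4F_j(z_{\mathcal I_j})\le\prod_{j=1}^4\|F_j\|_{\ell^2}\le\|f\|_2^4.$$
To see the first inequality, sum out one variable at a time. Cauchy–Schwarz and $\|\cdot\|_{\ell^\infty}\le\|\cdot\|_{\ell^2}$ replace each function containing that variable by its $\ell^2$ norm in that variable.

**Step 3: summing over shapes.** Each element of $S$ has $15$ possible types, and $\sum_{\ell\ge0}2^{-\ell}=2$. Thus (4.1) is at most $\sum_{l\ge0}(30/60)^l\|f\|_2^4=2\|f\|_2^4$. ∎

### 4.2. The logarithmic Sobolev inequality

For positive $g$, write $\operatorname{Ent}(g)=\tau(g\log g)-\tau(g)\log\tau(g)$. Set
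$$\alpha=1728\,\theta/\gamma=O(\gamma^{-1}k\log k),\qquad\beta=80\,\theta+1=O(k\log k).$$

**Proposition 4.2.** *Let $\mathbf H=H+H'$, where $H$ and $H'$ are spanning on $V$ and $V'$. For every positive definite $f\in\mathcal A_W$,*
$$\operatorname{Ent}(f^2)\le\alpha\langle f,\mathbf Hf\rangle+\beta\|f\|_2^2.$$

*Proof.* By averaging, we may assume that $H$ and $H'$ are sums over spanning trees. Order each tree by Lemma 2.2, concatenate the two orderings, and form the blocks of Section 3.

At most two of the sets $B_i\cup B_{i+1}$ meet both $V$ and $V'$. For these we use $Q_{B_i\cup B_{i+1}}\le1$, and for the others Theorem 2.1. Each consecutive pair of qubits lies in at most two such sets. Proposition 3.1 and Lemma 2.2 therefore give
$$N\le20+432\,\gamma^{-1}\mathbf H. \tag{4.2}$$

The operator $\mathrm e^{-z\theta N}$ is unitary on $L^2$ when $\operatorname{Re}z=0$. By Proposition 4.1, it has $L^2\to L^4$ norm at most $2^{1/4}$ when $\operatorname{Re}z=1$. Stein interpolation gives, for $z\in[0,1]$,
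$$\|\mathrm e^{-z\theta N}f\|_{p(z)}\le2^{z/4}\|f\|_2,\qquad\frac1{p(z)}=\frac12-\frac z4.$$
Equality holds at $z=0$. Differentiate there, using $p'(0)=1$ and
$$\partial_p\log\|f\|_p=\frac{\operatorname{Ent}(f^p)}{p^2\,\tau(f^p)}.$$
The result is
$$\operatorname{Ent}(f^2)\le4\theta\langle f,Nf\rangle+(\log2)\|f\|_2^2.$$
Now apply (4.2). ∎

### 4.3. Smoothing by rounds

**Proposition 4.3.** *If $\mathbf K_1,\dots,\mathbf K_j$ are doubled rounds with parameter $s$, then*
$$\|\mathbf K_j\cdots\mathbf K_1\|_{2\to p}\le\mathrm e^{\beta/2}\qquad\text{for }p=2\mathrm e^{2sj/\alpha}.$$

*Proof.* We begin with Gross's argument for $\mathrm e^{-t\mathbf H}$, which is an average of unitary conjugations.

Let $f=\sum_ix_i\Pi_i$ be the spectral decomposition of a positive definite $f$. For real functions $\phi$ and $\psi$,
$$\langle\phi(f),Q_e\psi(f)\rangle=\tfrac12\sum_{i,l}\tau(\Pi_iP_e\Pi_l)\bigl(\phi(x_i)-\phi(x_l)\bigr)\bigl(\psi(x_i)-\psi(x_l)\bigr).$$
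The coefficients $\tau(\Pi_iP_e\Pi_l)$ are nonnegative. The scalar inequality
$$(x^{p-1}-y^{p-1})(x-y)\ge\frac{4(p-1)}{p^2}\bigl(x^{p/2}-y^{p/2}\bigr)^2$$
therefore gives $\langle f^{p-1},\mathbf Hf\rangle\ge\frac{4(p-1)}{p^2}\langle f^{p/2},\mathbf Hf^{p/2}\rangle$.

Put $f_t=\mathrm e^{-t\mathbf H}f$ and $p=p(t)=1+\mathrm e^{4t/\alpha}$, so that $p'=4(p-1)/\alpha$. By Proposition 4.2,
$$\frac{d}{dt}\log\|f_t\|_{p}\le\frac{p'}{p^2}\cdot\frac{\operatorname{Ent}(f_t^p)-\alpha\langle f_t^{p/2},\mathbf Hf_t^{p/2}\rangle}{\tau(f_t^p)}\le\frac{\beta p'}{p^2}.$$
Let $\kappa=p(s)/2$, so that $\kappa\ge\mathrm e^{2s/\alpha}$. Integration yields
$$\|\mathrm e^{-s\mathbf H}f\|_{2\kappa}\le\exp\Bigl(\frac\beta2-\frac\beta{2\kappa}\Bigr)\|f\|_2. \tag{4.3}$$

This extends to all $f$. Indeed, if $\Psi$ is completely positive, applying it to the positive matrix $\begin{pmatrix}|f^*|&f\\f^*&|f|\end{pmatrix}$ shows that $\Psi f=(\Psi|f^*|)^{1/2}Z(\Psi|f|)^{1/2}$ for some contraction $Z$. Hölder's inequality then reduces (4.3) to the positive case.

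Now write $\mathbf K=\mathrm e^{-s\mathbf H}(\mathrm e^{s\mathbf H}\mathbf K)$. By (2.4), the bound (4.3) also holds with $\mathbf K$ in place of $\mathrm e^{-s\mathbf H}$. Interpolating with $\|\mathbf K\|_{\infty\to\infty}\le1$ gives
$$\|\mathbf K\|_{p\to\kappa p}\le\exp\Bigl(\frac\beta p-\frac\beta{\kappa p}\Bigr)\qquad(p\ge2).$$
Apply this with $p=2,2\kappa,\dots,2\kappa^{j-1}$. The exponents telescope to at most $\beta/2$. ∎

## 5. Designs in logarithmic depth

### 5.1. Upper bound

*Proof of Theorems 1.1 and 1.2.* By Proposition 2.3 and Lemma 2.4, the circuit contains independent rounds with parameter $s=s(h)$ or $s=\varphi/2$, respectively.

Take $j=\lceil(\alpha/2s)\log(nk)\rceil$, so that $p\ge2nk$ in Proposition 4.3. Elements of $\mathcal A_W$ are matrices of size $2^{2nk}$, and hence
$$\|g\|_\infty\le2^{2nk/p}\|g\|_p\le2\|g\|_p.$$
Thus Lemma 2.5 applies with $\Lambda=2\mathrm e^{\beta/2}$ and
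$$u=\Bigl\lceil\frac{24}{s\gamma}\bigl(\beta+\log(4/\varepsilon)\bigr)\Bigr\rceil.$$
The number of rounds required is $2(2j+u)=O(s^{-1}T_\star)$. ∎

### 5.2. Lower bound

The order of the following bound is due to [7]. We include a short proof for completeness.

**Proposition 5.1.** *If a circuit of $t$ Haar-random gates is an $\varepsilon$-approximate $k$-design with $k\ge2$ and $\varepsilon<1$, then*
$$t\ge\frac{n\log(n/3)}{2\log15}.$$
*In particular, a layered circuit needs depth at least $\log(n/3)/\log15$.*

*Proof.* Let $\psi=U|0\cdots0\rangle$, and let $Z_A$ be the product of the Pauli matrices $Z_x$ over $x\in A$. A $k$-design is a $2$-design, so Parseval's identity gives
$$\sum_{A\subset V}\mathbb E\langle\psi|Z_A|\psi\rangle^2=2^n\,\mathbb E\sum_y|\psi_y|^4\le2(1+\varepsilon)\le4.$$

Second moments are unchanged if the gates are replaced by uniform two-qubit Clifford gates. Each such gate acting on $x$ fixes $Z_x$ up to sign with probability $1/15$. If $t_x$ gates act on $x$, the term $A=\{x\}$ is therefore at least $15^{-t_x}$, conditionally on the positions. The term $A=\varnothing$ equals $1$. Since $\sum_xt_x=2t$, convexity gives $1+n\,15^{-2t/n}\le4$. ∎

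## 6. Additive depth on lattices

The factor $\log n$ in Section 5.1 came from raising $p$ to the order of $nk$. On a graph of polynomial growth we first localize the defects, after which a much smaller $p$ suffices.

Throughout this section we work in the setting of Theorem 1.3, with $s=s(h)$, and constants may depend on $h$ and $d$. Let $\mathbf G=G\sqcup G$ be the doubled graph on $W$. Its degrees are at most $h$. All doubled rounds below are formed from the given groups of layers or their reversals.

### 6.1. Residual weight of separated cones

**Lemma 6.1.** *Let $A_1,\dots,A_m$ be connected subsets of $\mathbf G$, each of size at least $r$, whose $hL$-neighborhoods are disjoint. Then*
$$\|Q_{A_1}\cdots Q_{A_m}\mathbf K_L\cdots\mathbf K_1\|\le\mathrm e^{-s\gamma Lm/24}.$$

*Proof.* Let $\Gamma_i$ be the backward cone of $A_i$ in the last round. That is, $\Gamma_i$ is the smallest set of gates of that round which contains those touching $A_i$, and contains every earlier gate overlapping one of its members.

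The support $A_i'$ of $\Gamma_i$ contains $A_i$ and lies within distance $h$ of it. Since the round uses every edge, $\Gamma_i$ is a connected circuit of at most $h$ layers on $A_i'$. Let $K_{\Gamma_i}$ be its moment operator. Commuting disjoint gates, we can write
$$\mathbf K_L=K_{\rm out}\prod_iK_{\Gamma_i},$$
where $K_{\rm out}$ touches no $A_i$ and so commutes with every $Q_{A_i}$.

Split $K_{\Gamma_i}$ into its Yellow part $P_{A_i'}$ and the residual $K_{\Gamma_i}-P_{A_i'}$. Since $Q_{A_i}P_{A_i'}=0$,
$$Q_{A_i}K_{\Gamma_i}=Q_{A_i}(K_{\Gamma_i}-P_{A_i'})Q_{A_i'}.$$
By (2.3), applied on $A_i'$, the residual has norm at most $\mathrm e^{-s\gamma/24}$. Thus
$$Q_{A_1}\cdots Q_{A_m}\mathbf K_L=Z\,Q_{A_1'}\cdots Q_{A_m'},\qquad\|Z\|\le\mathrm e^{-s\gamma m/24}.$$
Induction on $L$ completes the proof. ∎

### 6.2. Operators with localized defects

For $O\subset W$, define the $*$-algebra
$$\mathcal B(O)=\mathcal A_O\otimes\bigotimes_C\operatorname{span}\{u_\pi^C:\pi\in S_k\},$$
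where $C$ runs over the components of $\mathbf G\setminus O$. It increases with $O$. A gate disjoint from $O$ fixes it pointwise. Hence one layer maps $\mathcal B(O)$ into $\mathcal B(O^+)$, where $O^+$ is the $1$-neighborhood of $O$.

**Lemma 6.2.** *For $g\in\mathcal B(O)$ and $p\ge2$,*
$$\|g\|_\infty^p\le2^{kr(2+(h+1)|O|)}\|g\|_p^p.$$

*Proof.* Replacing $g$ by $|g|^{p/2}\in\mathcal B(O)$, we may take $p=2$. The graph $\mathbf G\setminus O$ has at most $2+h|O|$ components. Let $O'$ be the union of $O$ and the components of size less than $r$. Let $q$ be the number of remaining components.

Write $g=\sum_{\boldsymbol\pi\in S_k^q}g_{\boldsymbol\pi}\otimes u_{\boldsymbol\pi}$ with $g_{\boldsymbol\pi}\in\mathcal A_{O'}$. By (2.1), $\sum_{\boldsymbol\pi}\|g_{\boldsymbol\pi}\|_2^2\le2^q\|g\|_2^2$. Therefore
$$\|g\|_\infty^2\le(k!)^q\sum_{\boldsymbol\pi}\|g_{\boldsymbol\pi}\|_\infty^2\le(2\cdot k!)^q\,2^{k|O'|}\|g\|_2^2.$$
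Each component, large or small, contributes a factor of at most $2^{kr}$, and $O$ contributes $2^{k|O|}$. ∎

### 6.3. Proof of Theorem 1.3

Put $R=r+\lceil\log_2n\rceil$. If $n<2R$, then $n=O(\log k)$ and Theorem 1.1 already gives the result. Assume that $n\ge2R$.

**Step 1: cells and defects.** Order each copy of $G$ along a spanning tree by Lemma 2.2. Cut each ordering into at least two intervals, called *cells*, with lengths in $[R,2R)$. There are at most $n$ cells in total.

A *link* is the union of two distinct cells joined by an edge of $\mathbf G$. There are at most $n^2$ links. Each link $\ell$ has diameter at most $13R$; fix a vertex $x_\ell$ in it.

For a cell $B$, the space $\mathcal A_B$ is the direct sum of the lines $\mathbb Cu_\pi^B$ and the range of $Q_B$, which we label by $*$. Taking tensor products gives
$$\mathcal A_W=\bigoplus_\eta\mathcal L_\eta,\qquad\eta\in(S_k\cup\{*\})^{\rm cells}.$$
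By (2.1) and polar decomposition, the splitting of each $\mathcal A_B$ is the image of an orthogonal splitting under a map whose singular values are within $1/(20n)$ of $1$. The tensor product of these maps has condition number at most $2$. Consequently, the projection onto any sum of the $\mathcal L_\eta$, along the others, has norm at most $2$.

A link is *defective* for $\eta$ unless its two cells carry the same element of $S_k$. Put
$$L=\Bigl\lceil\frac{24}{s\gamma}\log(4n^2)\Bigr\rceil,\qquad\rho=13R+hL.$$
For each $\eta$, choose a maximal set $X(\eta)$ of defective links whose vertices $x_\ell$ are at pairwise distances greater than $2\rho$. Let $E_X$ be the projection onto $\bigoplus_{X(\eta)=X}\mathcal L_\eta$ along the other summands. Then $\sum_XE_X=1$ and $\|E_X\|\le2$.

**Step 2: the cost of defects.** For $\ell\in X$, let $A_\ell$ be the ball of radius $13R$ about $x_\ell$. It contains $\ell$, so the range of $P_{A_\ell}$ lies in the sum of those $\mathcal L_\eta$ for which $\ell$ is not defective. Thus $E_X=E_X\prod_{\ell\in X}Q_{A_\ell}$. Lemma 6.1 gives
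$$\|E_X\mathbf K_L\cdots\mathbf K_1\|\le2\,(4n^2)^{-|X|}. \tag{6.1}$$

**Step 3: smoothing near the defects.** Let $O_X$ be the union of the balls of radius $3\rho$ about the vertices $x_\ell$, $\ell\in X$. If $X(\eta)=X$, maximality shows that every defective link lies in $O_X$. Outside $O_X$, every qubit therefore carries a permutation, and adjacent qubits carry the same one. So the range of $E_X$ lies in $\mathcal B(O_X)$.

After $j$ further rounds, this range is mapped into $\mathcal B(O)$ for a set $O$ with
$$|O|\le v|X|,\qquad v=(6\rho+2hj+1)^d.$$
Both $\rho$ and $\alpha$ are bounded by fixed powers of $k\log n$. Hence, for a large enough constant $C$, the choice $j=\lceil C\alpha\log(k\log n)\rceil$ gives
$$p:=2\mathrm e^{2sj/\alpha}\ge kr(h+1)v.$$
Lemma 6.2 then yields $\|g\|_\infty\le2^{1+|X|}\|g\|_p$ on $\mathcal B(O)$. Combining this with Proposition 4.3 and (6.1),
$$\|\mathbf K_{L+j}\cdots\mathbf K_1\|_{2\to\infty}\le4\mathrm e^{\beta/2}\sum_X(2n^2)^{-|X|}\le8\mathrm e^{\beta/2}.$$

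**Step 4: conclusion.** The same estimate holds for adjoint products. Lemma 2.5 applies with $\Lambda=8\mathrm e^{\beta/2}$, with $L+j$ in place of $j$, and with $u=O(\gamma^{-1}(\beta+\log(1/\varepsilon)))$. The resulting depth is
$$O\Bigl(\gamma^{-1}\bigl(\log(n/\varepsilon)+k\log k\,\log(k\log n)\bigr)\Bigr).$$
Finally, the inequality $y\log x\le x+y\log y$, with $x=\log n$ and $y=k\log k$, gives $k\log k\,\log\log n=O(\log n+k\log^2k)$. ∎

## Appendix A. Exponential detectability

We prove Proposition 2.3. It is an exponential-moment form of the detectability lemma of Aharonov, Arad, Landau and Vazirani [1]. Their proof also shows that having many violated constraints is exponentially unlikely.

Let $E$ be the set of gates, with repeated pairs counted separately. Two gates are *adjacent* if they share a qubit. They are *close* if their distance in the adjacency graph is at most $2h$. Each gate is close to at most $\Delta=\Delta(h)$ gates, including itself.

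A set $Y\subset E$ is *sparse* if no two distinct members are close. For sparse $Y$ put $Q_Y=\prod_{e\in Y}Q_e$. Let $\zeta=2^{-\Delta-\Delta^2}$. We prove that, for all $f$ and $g$ and for small enough $s=s(h)$,
$$\sum_{Y\text{ sparse}}\zeta^{|Y|}\|Q_YKf\|^2\le\|f\|^2, \tag{A.1}$$
$$\langle g,\mathrm e^{2sH}g\rangle\le\sum_{Y\text{ sparse}}\zeta^{|Y|}\|Q_Yg\|^2. \tag{A.2}$$
The proposition follows on taking $g=Kf$.

**Step 1: proof of (A.1).** For $Z\subset E$, let $K_Z$ be the product defining $K$, with $P_e$ replaced by $Q_e$ for each $e\in Z$. Applying Pythagoras' theorem one gate at a time gives
$$\sum_Z\|K_Zf\|^2=\|f\|^2. \tag{A.3}$$

Let $F(e)$ be the set of gates other than $e$ that can be reached from $e$ by a chain of adjacent gates in strictly increasing layers. These lie within distance $h-1$ of $e$. For $Z\subset F(e)$, let $K_Z^{(e)}$ be the ordered product over $F(e)$, with $Q$ at the gates of $Z$ and $P$ at the others. These operators sum to $1$, and $Q_eP_e=0$. Therefore
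$$Q_eK^{(e)}_\varnothing P_e=-\sum_{\varnothing\ne Z\subset F(e)}Q_eK_Z^{(e)}P_e. \tag{A.4}$$

Let $Y$ be sparse. The sets $\{e\}\cup F(e)$, for $e\in Y$, act on disjoint sets of qubits. Any later gate adjacent to a member of one of these sets belongs to that set. Commuting disjoint gates, we can thus write
$$K=\Bigl(\prod_{e\in Y}K^{(e)}_\varnothing P_e\Bigr)K',$$
where $K'$ is the ordered product of the remaining gates. The same reordering is valid for $K_Z$ whenever $Z\subset\bigcup_{e\in Y}F(e)$.

Let $\mathcal Z(Y)$ be the family of subsets of $\bigcup_{e\in Y}F(e)$ that meet $F(e)$ for every $e\in Y$. By (A.4),
$$Q_YK=(-1)^{|Y|}Q_Y\sum_{Z\in\mathcal Z(Y)}K_Z.$$
Since $|\mathcal Z(Y)|\le2^{\Delta|Y|}$, Cauchy–Schwarz gives
$$\|Q_YKf\|^2\le2^{\Delta|Y|}\sum_{Z\in\mathcal Z(Y)}\|K_Zf\|^2.$$

If $Z\in\mathcal Z(Y)$, then $|Z|\le\Delta|Y|$, and every member of $Y$ is close to a member of $Z$. A given $Z$ therefore arises from at most $2^{\Delta|Z|}$ sets $Y$. Each contributes a coefficient
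$$(2^\Delta\zeta)^{|Y|}=2^{-\Delta^2|Y|}\le2^{-\Delta|Z|}.$$
So the total coefficient of $\|K_Zf\|^2$ is at most $1$, and (A.1) follows from (A.3).

**Step 2: proof of (A.2).** Expand $\mathrm e^{2sH}$ as a sum of words in the $Q_e$. Let $T_X$ collect the words whose set of letters is exactly $X$. Equivalently,
$$T_X=\sum_{X'\subset X}(-1)^{|X\setminus X'|}\exp\Bigl(2s\sum_{e\in X'}Q_e\Bigr).$$
This formula shows that $T_X=\prod_CT_C$, where $C$ runs over the components of $X$ under closeness. The coefficients of the words in $T_C$ are nonnegative and sum to $(\mathrm e^{2s}-1)^{|C|}$.

Choose one word for each component. Let $Y$ be the set of their first letters and $Y'$ the set of their last letters. Both sets are sparse. The words act on disjoint sets of qubits, so their product $\Theta$ is a contraction with $\Theta=Q_Y\Theta Q_{Y'}$. Hence $|\langle g,\Theta g\rangle|\le\|Q_Yg\|\,\|Q_{Y'}g\|$. It follows that
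$$|\langle g,T_Xg\rangle|\le(\mathrm e^{2s}-1)^{|X|}\max_Y\|Q_Yg\|^2,$$
where $Y$ runs over the sets containing exactly one gate from each component of $X$.

At most $(\mathrm e\Delta)^l$ connected sets of $l$ gates contain a given gate. Summing over $X$, the coefficient of $\|Q_Yg\|^2$ is therefore at most
$$\Bigl(\sum_{l\ge1}\bigl(\mathrm e\Delta(\mathrm e^{2s}-1)\bigr)^l\Bigr)^{|Y|}.$$
This is at most $\zeta^{|Y|}$ when $s$ is small enough in terms of $h$, which proves (A.2). ∎
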